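\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{$C^m$ Equivalence of Semialgebraic Sets and Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We prove that a $C^m$ change of coordinates carrying one semialgebraic object to another can be replaced, on any compact set and in any dimension, by a semialgebraic change of coordinates with the same number of derivatives.

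A subset of $\R^n$ is \emph{semialgebraic} if it is a finite Boolean combination of sets $\{p>0\}$, with $p$ a polynomial. Its \emph{complexity} is at most $N$ if $n$, the number of polynomials and their degrees are at most $N$. The same words apply to a map through its graph. Semialgebraic maps are not assumed continuous. Throughout, $m\geq1$ is a fixed integer.

Our starting point is the following problem, which Fefferman and Luli \cite{FL} solved over the plane. It contains the semialgebraic Whitney problem of Bierstone and Milman.

\begin{problem}[Linear Equations]\label{p1}
Let $\mathbf A$ be a matrix and $\phi$ a vector of semialgebraic functions. If $\mathbf Au=\phi$ has a $C^m$ solution $u$, can $u$ be chosen semialgebraic?
\end{problem}

We are concerned with its nonlinear counterparts, in which the unknown is a diffeomorphism. Two subsets of Euclidean spaces are \emph{$C^m$ diffeomorphic} if there is a bijection between them such that it and its inverse extend to $C^m$ maps of the ambient spaces.

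\begin{problem}[Differentiable Hauptvermutung]\label{p2}
If two compact semialgebraic sets are $C^m$ diffeomorphic, can the bijection and the two extensions be chosen semialgebraic?
\end{problem}

Two maps $f,g:\R^n\to\R^q$ are \emph{$C^m$ equivalent at $0$} if $g\circ F=f$ for a germ $F$ of $C^m$ diffeomorphism of $(\R^n,0)$. For indicator functions this is the ambient equivalence of germs of sets.

\begin{problem}[Classification of Germs]\label{p3}
If two semialgebraic maps are $C^m$ equivalent at $0$, can $F$ be chosen semialgebraic? Is $C^m$ equivalence of polynomial maps of given degree a semialgebraic condition on their coefficients?
\end{problem}

All three problems lead to an equation
\begin{equation}\label{eq}
g\circ F=f,
\end{equation}
with $f,g$ given and $F$ unknown. For Problem \ref{p1}, take $f(x,v)=(x,\mathbf A(x)v)$ and $g(x,v)=(x,\mathbf A(x)v-\phi(x))$. A solution $u$ yields the diffeomorphism $F(x,v)=(x,v+u(x))$. Conversely, every solution of \eqref{eq} has $F(x,0)=(x,u(x))$ with $\mathbf Au=\phi$. So, on compact sets, the linear problem is the case of fiberwise translations in our main result.

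\begin{theorem}\label{t1}
Let $f:\R^n\to\R^q$ and $g:\R^{n'}\to\R^q$ be semialgebraic, and let $E\subset\R^n$ be compact. Let $F$ be a $C^m$ submersion, for instance a diffeomorphism, satisfying \eqref{eq} on a neighborhood of $E$. Then for every $\eta>0$ there is a semialgebraic $C^m$ map $G$ on a neighborhood of $E$ with
\[
g\circ G=f,\qquad |\partial^\beta(G-F)|<\eta\quad\text{for }|\beta|\leq m.
\]
\end{theorem}

\begin{theorem}\label{t2}
Compact semialgebraic sets that are $C^m$ diffeomorphic are semialgebraically $C^m$ diffeomorphic.
\end{theorem}

\begin{theorem}\label{t3}
For every $N$ there is $N'$ such that semialgebraic maps of complexity at most $N$ which are $C^m$ equivalent at $0$ are so by a semialgebraic $C^m$ diffeomorphism of complexity at most $N'$.

Consequently, in a semialgebraic family $(f_p)$, $C^m$ equivalence at $0$ is a semialgebraic relation $p\sim p'$. It has semialgebraic normal forms: there is a semialgebraic map $\nu$ with $\nu(p)\sim p$, such that $\nu(p)=\nu(p')$ if and only if $p\sim p'$.
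\end{theorem}

Theorem \ref{t2} is false for $m=0$, by Milnor's counterexample to the Hauptvermutung \cite{Mi} together with \cite{SY}. It is also false without compactness, already for Nash manifolds \cite{S1}. We do not know whether Theorem \ref{t1} holds for maps $F$ that are not submersions.

Here is an outline of the proof. Solutions of \eqref{eq} cannot be averaged, so neither partitions of unity nor Helly's theorem apply to them. We use instead that they can be composed and inverted.

After localizing, $F$ is close to the identity. We then forget $F$ and keep only a first-order consequence of its existence: in a back-and-forth game of bounded length, one can go on producing mutually compatible jets that satisfy \eqref{eq}. The Main Lemma turns a winning position into a semialgebraic solution, which may be prescribed on a set where a solution is already known.

To prove the Main Lemma we attach to each point and length scale a real vector space, the directions in which jets can be moved by formal automorphisms of $g$. This space is a module over the ring of jets, and its rank grows as the scale shrinks. We use the free directions to normalize one jet at each point. The normalized jets are forced to be compatible down to the scale at which the rank jumps. At that scale local solutions exist by induction on the rank. They are patched by a second induction, on dimension.

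We now describe earlier work. For the linear problem, besides \cite{FL}, Aschenbrenner and Thamrongthanyalak \cite{AT} treated $C^1$ extension and Parusi\'nski and Rainer \cite{PR} treated $C^{1,\omega}$ extension. Bierstone, Campesato and Milman \cite{BCM} treated all dimensions with a loss of derivatives. Recently Bierstone and Campesato \cite{BC} treated equations on curves, and Jiang and Luli \cite{JL} studied inequalities in one variable.

For the nonlinear problem, the closest results concern Nash maps and infinitely many derivatives. By Artin's theorem \cite{Ar}, $C^\infty$ equivalent Nash germs are Nash equivalent. Analytically equivalent Nash maps between compact Nash manifolds are Nash equivalent, by Coste--Ruiz--Shiota \cite{CRS} for right equivalence and Shiota \cite{S2} for right-left equivalence. See also Fichou--Shiota \cite{FS} for normal crossing functions. We know of no earlier solution of Problems \ref{p2} and \ref{p3} for any finite $m\geq1$.

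Several ideas below are borrowed. The iterated sets of jets, the labels and the stopping scale follow the linear theory of Fefferman \cite{F} and Fefferman--Klartag \cite{FK}; see also \cite{CFIK}. The game is of Ehrenfeucht--Fra\"\i ss\'e type. Maps infinitely close to the identity were used to measure local triviality by Halupczok \cite{H}. Section \ref{sparse} adapts arguments of van den Dries \cite{vdD1} and Friedman--Miller \cite{FM}. Differentiation along a worst-case selection, in Section \ref{patching}, is the wing argument of stratification theory. As in \cite{FL}, we rely on Parusi\'nski's bound for logarithmic derivatives.

\section{Notation and Preliminaries}

Let $R$ be the ultrapower of $\R$ by a nonprincipal ultrafilter on $\mathbb N$. The word \emph{real} refers to $\R\subset R$. We write $a\lesssim b$ or $a=O(b)$ if $|a|\leq Cb$ for some real $C$, and $a\ll b$ or $a=o(b)$ if $|a|\leq cb$ for every real $c>0$. We write $a\asymp b$ if $a\lesssim b\lesssim a$. An element $a\lesssim1$ is \emph{bounded}, and has a real \emph{standard part}.

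Except in Sections \ref{sparse}, \ref{local} and \ref{deduce}, sets and maps are semialgebraic over $R$, and the points of $R^n$ at which we work are bounded. We use freely semialgebraic selection, dimension theory and calculus over $R$; see \cite{BCR,vdD2}. Since $R$ is $\aleph_1$-saturated, we have:

\begin{itemize}
\item[(U)] A semialgebraic set covered by an increasing sequence of semialgebraic sets lies in one of them.
\end{itemize}

Thus an estimate $\lesssim$ that holds at each point of a semialgebraic set holds with a single constant. Likewise, suppose that for each $u$ in a semialgebraic set there is a semialgebraic map satisfying given identities and estimates. Then such maps can be chosen in a semialgebraic family: apply (U) to their complexity and to the constants, and then select.

Fix $\epsilon,\rho_0\in R$ with $0<\epsilon\ll1$ and $0<\rho_0\leq1$, and a rational $\alpha\in(0,1]$. Our modulus of continuity is
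\begin{equation}\label{omega}
\omega(t)=\epsilon\min\{1,(t/\rho_0)^\alpha\}.
\end{equation}
It is nondecreasing, and $\omega(t)/t$ is nonincreasing.

Let $\cP$ be the space of polynomial maps $R^n\to R^n$ of degree at most $m$, and let $J_xh\in\cP$ be the Taylor polynomial of $h$ at $x$. For $t>0$ put
\[
(\sN_{x,t}h)(z)=\frac{(J_xh)(x+tz)}{\omega(t)\,t^m},
\]
and let $|h|_{x,t}$ be the largest absolute value of a coefficient of $\sN_{x,t}h$. Define $|h|_{x,0}\in\{0,\infty\}$ as the limit for $t\to0$. The quantity $|h|_{x,t}$ is nonincreasing in $t$. For $P\in\cP$ we have $|P|_{x',t'}\asymp|P|_{x,t}$ when $|x-x'|\lesssim t\asymp t'$.

Put $k(t)=m$ if $t\lesssim\rho_0$, and $k(t)=m-1$ if $t\gg\rho_0$. If $|h|_{x,t}\lesssim1$, the \emph{residue} $[h]_{x,t}$ is the standard part of $\sN_{x,t}h$, truncated to degree $k(t)$. The truncation is chosen so that
\begin{equation}\label{small}
|P|_{x,t'}\lesssim1\ \text{ and }\ t'\ll t\quad\Longrightarrow\quad[P]_{x,t}=0.
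\end{equation}
This holds coefficient by coefficient. Also $[P]_{x',t}=[P]_{x,t}$ if $|x-x'|\ll t$.

A $C^m$ map $h$ is \emph{controlled} on a ball of radius $r$ if for all $x,x'$ in the ball we have $|h|_{x,r}\lesssim1$ and
\begin{equation}\label{whit}
|J_xh-J_{x'}h|_{x,|x-x'|}\lesssim1.
\end{equation}
By Taylor's theorem, \eqref{whit} holds if the derivatives of $h$ of order $m+1$ are $O(\omega(r)/r)$. Conversely, suppose a semialgebraic field of polynomials on a dense subset of a ball satisfies \eqref{whit}. Then it extends by continuity to the ball, and by the definition of the derivative it is the Taylor field of a $C^m$ map.

If the coefficients of $P-\id$ are $O(\epsilon)$, then $P$ is invertible on every ball of real radius. Let $\Phi,\Phi_1,\Phi_2$ be composites of such maps and their inverses. Each derivative of $\Phi-\id$ is $O(\epsilon)$, so $\Phi$ satisfies \eqref{whit}. For $t\leq1$,
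\begin{equation}\label{comp}
\begin{aligned}
\sN_{x,t}(h\circ\Phi)&=(I+o(1))\,\sN_{\Phi(x),t}h,\\
\sN_{x,t}(\Phi\circ\Phi_1-\Phi\circ\Phi_2)&=(I+o(1))\,\sN_{x,t}(\Phi_1-\Phi_2),
\end{aligned}
\end{equation}
where $o(1)$ is a linear operator on $\cP$ with infinitesimal entries. The first formula is the chain rule. For the second, write $\Phi\circ\Phi_1-\Phi\circ\Phi_2=\mathbf B\cdot(\Phi_1-\Phi_2)$, where $\mathbf B$ is an average of $D\Phi$, and note that the derivatives of $\mathbf B-I$ are $O(\epsilon)$.

\section{Tools}

\subsection{Logarithmic Derivatives}

\begin{theorem}[Parusi\'nski \cite{P1,P2}]\label{par}
Let $\psi$ be a semialgebraic function on an open set $U\subset R^d$. There is a closed, nowhere dense semialgebraic set $Z\supset\partial U$ such that $\psi$ is smooth on $U\setminus Z$ and $|\nabla\psi(u)|\dist(u,Z)\lesssim|\psi(u)|$ there.
\end{theorem}

This is the inequality for real semialgebraic families, with a constant independent of the parameter, that is stated in \cite[Theorem 4]{FL}. By induction on the dimension of the parameter set, all fibers of the exceptional set may be taken nowhere dense. A function over $R$ is a member of a real family, which gives the form above.

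Applying the theorem also to the derivatives of $\psi$, we obtain $Z$ such that
\begin{equation}\label{prep}
|\partial^\gamma\psi(u)|\lesssim t^{-|\gamma|}|\psi(u)|\qquad\text{if }\dist(u,Z)\gtrsim t\text{ and }|\gamma|\leq m+2.
\end{equation}
We then say that $Z$ \emph{prepares} $\psi$. Let $S_u\in\cP$ and $b(u)\in R^n$ depend on $u$, and let $Z$ prepare the entries of $Db$ and the Taylor coefficients of $S_u$ at $b(u)$. Leibniz's rule gives, for $|\gamma|\leq m+2$,
\begin{equation}\label{leib}
|\partial_u^\gamma S_u|_{b(u),t}\lesssim t^{-|\gamma|}|S_u|_{b(u),t}\qquad\text{if }\dist(u,Z)\gtrsim t\text{ and }|Db(u)|\lesssim1.
\end{equation}

\subsection{Thin Sets}

\begin{lemma}\label{thin}
If $X\subset R^d$ contains no ball of positive real radius, then the standard parts of its bounded points lie in a real algebraic hypersurface whose degree is bounded in terms of the complexity of $X$. In particular, if $Z$ is nowhere dense, every ball of radius $r$ contains a ball of radius $\asymp r$ at distance $\gtrsim r$ from $Z$.
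\end{lemma}

\begin{proof}
The boundary of $X$ lies in the zero set of a polynomial of bounded degree whose largest coefficient has absolute value $1$. Every point of $X$ is infinitely close to the boundary. Take the standard part of that polynomial. The last assertion follows by rescaling.
\end{proof}

\subsection{Sparse Sequences}\label{sparse}

The next lemma will replace an arbitrary modulus of continuity by \eqref{omega}. A set $T=\{t_0>t_1>\cdots\}\subset(0,1)$ is \emph{$N$-sparse} if $t_{j+1}\leq t_j^N$ for all $j$.

\begin{lemma}\label{fast}
Let $\varphi(p)$ be a first-order formula in the language of ordered fields with an extra unary predicate. There is $N\geq2$ with the following property. For each real tuple $p$ there is $\tau>0$ such that $\varphi(p)$ has the same truth value in $(\R,T)$ for all $N$-sparse $T$ with $t_0<\tau$.
\end{lemma}

\begin{proof}
Otherwise, for each $N$ there are $p_N$ and $N$-sparse sets $T_N,T_N'$ that disagree on $\varphi(p_N)$. Enumerate the semialgebraic functions defined over $\mathbb Q$. We can take $\max T_N$ and $\max T_N'$ below all positive values at $p_N$ of the first $N$ of them. The ultraproducts $(R,T)$ and $(R,T')$ are $\aleph_1$-saturated and disagree on $\varphi(p)$. The elements $t_0=\max T$ and $t_0'=\max T'$ lie below all positive elements of the real closure $\Bbbk_0$ of $\mathbb Q(p)$.

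Each $t\in T$ has a next smaller element $t^+\in T$, and $t^+\leq t^N$ for all $N\in\mathbb N$. The \emph{neighbors} of $a\in(0,t_0]$ are the $t,t^+$ with $t^+<a\leq t$. Call a countable real closed subfield \emph{full} if it contains $p$, $t_0$, and the neighbors of its elements. Define the same notions for $T'$. We show that the isomorphisms $\Bbbk\to\Bbbk'$ of full subfields that fix $p$ and match $T$ with $T'$ form a nonempty back-and-forth system. This contradicts the disagreement on $\varphi(p)$.

First we adjoin an element $t\in T\setminus\Bbbk$. Let $(\tau_j)_{j\in\mathbb Z}$ be its iterated successors and predecessors in $T$. They all lie in one cut of $\Bbbk$, determined by their cut in $T\cap\Bbbk$. By saturation there is a chain $(\tau_j')$ in $T'$ lying in the corresponding cut. For $a\in\Bbbk\cap(0,1]$, either $a<\tau_j^N$ for all $j,N$, or $\tau_j<a^N$ for all $j,N$. Hence a monomial $a^{\pm1}\prod\tau_j^{q_j}$ with rational $q_j$, not all zero, is infinite or infinitesimal. Which of the two occurs is decided by $a^{\pm1}$ in the first case, and by the exponent of the smallest $\tau_j$ present in the second.

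So every nonzero polynomial in the $\tau_j$ over $\Bbbk$ has a dominant term, and the corresponding term dominates for the $\tau_j'$. The isomorphism therefore extends, by $\tau_j\mapsto\tau_j'$, to the real closures. A positive element of the real closure is comparable to a monomial with rational exponents. If it is at most $t_0$, its neighbors are thus finitely many steps from an element of $T\cap\Bbbk$ or from a $\tau_j$. So the new fields are full, and $T$ is matched with $T'$. The same argument, applied over $\Bbbk_0$ to the chain $t_0,t_0^+,\dots$, shows that the system is nonempty.

Now we adjoin an arbitrary $x$. After countably many steps of the first kind, $\Bbbk$ contains the neighbors of all elements of the real closure of $\Bbbk(x)$. If $x\notin\Bbbk$, choose $x'$ in the corresponding cut of $\Bbbk'$ and extend to the real closures. An element strictly between $t^+$ and $t$ in $T\cap\Bbbk$ goes strictly between their images, which are consecutive in $T'$. So the extension again belongs to the system.
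\end{proof}

\section{Preliminary Reductions}

In this section we state the Main Lemma and derive Theorems \ref{t1}--\ref{t3} from it.

\subsection{The Game and the Main Lemma}

Let $f,g:R^n\to R^q$ be semialgebraic. A \emph{solution} is a semialgebraic $C^m$ map satisfying \eqref{eq} on an open set.

Let $(x,P)\in R^n\times\cP$. A \emph{source move} from $(x,P)$ is a point $\zeta\neq x$, and has \emph{length} $d=|\zeta-x|$. A \emph{target move} is a point $\zeta\neq P(x)$, and has length $d=|\zeta-P(x)|$. For $M\geq1$ in $R$, an \emph{$M$-answer} is a pair $(x',P')$ with $x'=\zeta$ for a source move, $P'(x')=\zeta$ for a target move, and
\[
|x'-x|\leq Md,\qquad|P'-P|_{x,d}\leq M.
\]
For $0<r\leq1$ we define semialgebraic sets $\Gamma_l^M(r)$ by induction.
\begin{itemize}
\item $(x,P)\in\Gamma_0^M(r)$ if $g(P(x))=f(x)$ and the coefficients of $P-\id$ are at most $M\epsilon$ in absolute value.
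\item $(x,P)\in\Gamma_{l+1}^M(r)$ if $(x,P)\in\Gamma_0^M(r)$ and every move of length at most $r/M$ has an $M$-answer in $\Gamma_l^M(r)$.
\end{itemize}
These sets increase with $M$ and decrease with $l$ and $r$. Moves of length zero may therefore be allowed too, and answered by $(x,P)$ itself.

Let $\Gamma_l(r)$ be the union of the $\Gamma^M_l(r)$ over real $M$. We write $\Gamma_l^{f,g}(r)$ when $f,g$ need to be named. An \emph{answer} is an $M$-answer for some real $M$. By (U),
\begin{equation}\label{crit}
\parbox{0.85\textwidth}{a pair in $\Gamma_0(r)$ lies in $\Gamma_{l+1}(r)$ if and only if every move of length $\ll r$ has an answer in $\Gamma_l(r)$.}
\end{equation}
An answer to a move of length $d$ satisfies $P'(x')-P(x)=x'-x+o(d)$, because $m\geq1$. So both displacements have length $(1+o(1))d$.

Let $B$ be an open ball of radius $r\leq1$, and let $P_0\in\cP$. We say that $(B,P_0)$ has the \emph{extension property} if the following holds.
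\begin{itemize}
\item[] Let $A\subset B$, possibly empty, and let $c>0$ be real. Let $K$ be a solution on $\bigcup_{x\in A}B(x,cr)$ such that $K-P_0$ is controlled on each of these balls. Then there is a solution $G$ on $B$ such that $G-P_0$ is controlled on $B$ and $G=K$ on $A$.
\end{itemize}
The property passes to sub-balls of comparable radius. It is unaffected if $P_0$ is replaced by $P$ with $|P-P_0|_{x,r}\lesssim1$ for $x\in B$.

\begin{lemma}[Main Lemma]\label{main}
There is an integer $L$, depending only on $m$ and $n$, for which the following holds. Let $B$ be a ball of radius $r\leq1$, and let $P_0\in\cP$. Suppose that for each $x\in\overline B$ there is $(x,P)\in\Gamma_L(r)$ with $|P-P_0|_{x,r}\lesssim1$. Then $(B,P_0)$ has the extension property.
\end{lemma}

\subsection{A Uniform Local Statement}\label{local}

We return to the real field.

\begin{lemma}\label{unif}
There is $c_*\in(0,\frac12]$, depending only on $m,n$, such that for all $N$ and $c>0$ there is $N'$ with the following property. Let $f,g:\R^n\to\R^q$, $A\subset B(0,c_*)$ and $K$ be semialgebraic of complexity at most $N$, and let $0<\epsilon<1/N'$. Suppose that
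\begin{itemize}
\item some $C^m$ map $F$ satisfies \eqref{eq} on the closed unit ball, with $\|F-\id\|_{C^m}\leq\epsilon$;
\item $K$ is a $C^m$ solution on the $c$-neighborhood of $A$, with $\|K-\id\|_{C^m}\leq\epsilon$.
\end{itemize}
Then there is a semialgebraic $C^m$ solution $G$ on $B(0,c_*)$, of complexity at most $N'$, with $\|G-\id\|_{C^m}\leq N'\epsilon$ and $G=K$ on $A$.
\end{lemma}

\begin{proof}
The sets $\Gamma_l^M(r)$ make sense over $\R$ for any positive function $\omega$, and they grow with $\omega$. Let $2\epsilon\mu$ be a modulus of continuity for the derivatives of $F$ of order $m$, with $0<\mu\leq1$ nondecreasing and $\mu(0+)=0$. We can answer moves by jets of $F$, using the inverse function theorem for target moves. Hence, for small $\epsilon$ and some $M=M(m,n)\geq2$,
\begin{equation}\label{win}
(0,J_0F)\in\Gamma_{L+1}^M(1)
\end{equation}
whenever $\omega\geq\epsilon\mu$. Put $c_*=1/M$.

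For a sparse set $T$, let $\omega_T=\epsilon$ on $(t_1,\infty)$ and $\omega_T=\epsilon t_{j-1}$ on $(t_{j+1},t_j]$ for $j\geq1$. For $\omega=\omega_T$, statement \eqref{win} is a formula in $(\R,T)$. The formula depends only on $m,n,N$, and its parameters are $\epsilon$, $J_0F$ and the coefficients describing $f,g$. Let $N_0$ be the exponent given by Lemma \ref{fast}.

There are $N_0$-sparse sets with $t_0$ arbitrarily small and $\mu(t_{j+1})\leq t_j$. For these $\omega_T\geq\epsilon\mu$, so \eqref{win} holds. It therefore also holds for some $T$ with $t_{j+1}=t_j^{N_0}$. Consequently \eqref{win} holds for the modulus \eqref{omega}, with $\alpha=N_0^{-2}$ and $\rho_0=t_1$.

Suppose that the lemma fails for every $N'$, and take the ultraproduct of a sequence of counterexamples. We obtain $f,g,A,K$ over $R$ and $\epsilon\ll1$, satisfying \eqref{win} for a modulus \eqref{omega}. By the \L ojasiewicz inequality over $R$ \cite[\S2.6]{BCR}, the derivatives of $K$ of order $m$ are H\"older on the closed $c/2$-neighborhood of $A$, with a rational exponent and a constant in $R$. Decreasing $\alpha$ and $\rho_0$, which preserves \eqref{win}, we make $K-\id$ controlled on $B(x,c/2)$ for all $x\in A$.

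By \eqref{win}, the Main Lemma applies to $(B(0,c_*),\id)$. It gives a solution $G$ of finite complexity with $\|G-\id\|_{C^m}\lesssim\epsilon$ and $G=K$ on $A$. By \L o\'s's theorem this contradicts the choice of the sequence.
\end{proof}

\subsection{Deduction of the Theorems}\label{deduce}

Let $F$ be a $C^m$ local diffeomorphism satisfying \eqref{eq} near a compact set $E\subset\R^n$. For $a$ near $E$ let $P_a=J_aF$. There is a positive function $\theta(\rho)$, tending to $0$ with $\rho$, such that $|\partial^\beta(F-P_a)|\leq\theta(\rho)\rho^{m-|\beta|}$ on $\overline B(a,\rho)$ for $|\beta|\leq m$. For small $\rho$ put
\[
f^a(z)=f(a+\rho z),\quad g^a(z)=g(P_a(a+\rho z)),\quad G^a(z)=\frac{P_a^{-1}(G(a+\rho z))-a}{\rho}.
\]
The complexity of $f^a,g^a$ is bounded independently of $a,\rho$, and $g\circ G=f$ becomes $g^a\circ G^a=f^a$. The maps $P_a$ and their local inverses have uniformly bounded derivatives of each order. So on subsets of $\overline B(a,\rho)$ the estimates
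\begin{equation}\label{close}
|\partial^\beta(G-F)|\leq C\theta(\rho)\rho^{m-|\beta|}\qquad(|\beta|\leq m)
\end{equation}
and $\|G^a-\id\|_{C^m}\leq C\theta(\rho)\rho^{m-1}$ imply each other, with a change of $C$ independent of $a,\rho$. In particular $F^a\to\id$ in $C^m$ as $\rho\to0$.

\begin{proof}[Proof of Theorem \ref{t3}]
Append the indicator function of $\{0\}$ to $f$ and to $g$, so that all solutions fix $0$. Apply Lemma \ref{unif} to $f^0,g^0,F^0$, with $A=\emptyset$ and $\rho$ small. The resulting solution has bounded complexity and is a local diffeomorphism. The existence of a $C^m$ equivalence of bounded complexity is a first-order condition, so $\sim$ is semialgebraic. Every semialgebraic equivalence relation has a semialgebraic choice of representatives \cite[Chapter 6]{vdD2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose first that $n=n'$. Consider the points of the lattice $\frac{c_*\rho}{2\sqrt n}\mathbb Z^n$ within distance $c_*\rho/2$ of $E$. Color them with colors $1,\dots,J$, where $J=J(m,n)$, so that balls $B(a,\rho)$ of the same color are disjoint. Put $r_j=c_*\rho(1-j/(2J))$.

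We construct semialgebraic solutions $G_j$ on the union of the balls $B(a,r_j)$ of color at most $j$. They will satisfy \eqref{close}, and both the constant $C$ and the complexity on each ball will be bounded independently of $\rho$. We start with the empty map $G_0$.

Given $G_j$ and a point $a$ of color $j+1$, let $A$ be the part of $B(a,c_*\rho)$ covered by the balls $B(a',r_{j+1})$ of color at most $j$. The map $G_j$ is defined on the $c_*\rho/(2J)$-neighborhood of $A$, and boundedly many balls are involved. So for small $\rho$, Lemma \ref{unif} applies to $f^a,g^a,F^a$ and $K=G_j^a$. It gives a solution on $B(a,c_*\rho)$ that agrees with $G_j$ on $A$. Restricting these solutions and $G_j$ to the balls of radius $r_{j+1}$, we obtain $G_{j+1}$. The domain of $G_J$ contains $E$, and \eqref{close} gives the required approximation when $\rho$ is small.

For a submersion, choose a polynomial matrix $\mathbf B(x)$ such that $DF(x)\mathbf B(x)$ is invertible on $E$. Then $\hat F(x,v)=(F(x),x+\mathbf B(x)v)$ is a local diffeomorphism near $E\times\{0\}$. It satisfies $\hat g\circ\hat F=\hat f$ for $\hat f(x,v)=f(x)$ and $\hat g(y,z)=g(y)$. Approximate it by a semialgebraic solution $\hat G$, and let $G(x)$ be the first component of $\hat G(x,0)$.
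\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $h$ and $h'$ be $C^m$ extensions of a bijection $X\to Y$ and of its inverse. The diffeomorphism $F(x,y)=(x-h'(y+h(x)),\,y+h(x))$ carries $X\times\{0\}$ onto $\{0\}\times Y$. Apply Theorem \ref{t1} to the indicator functions of these two sets, on a large closed ball. For small $\eta$, the map $G$ embeds the ball, and the interior of its image contains $\{0\}\times Y$. So $G$ carries $X\times\{0\}$ onto $\{0\}\times Y$. After restriction, projection and multiplication by semialgebraic cutoff functions, $G$ and $G^{-1}$ give the two extensions.
\end{proof}

It remains to prove Lemma \ref{main}. From now on we work over $R$.

\section{The Structure of Winning Positions}

\subsection{Composition and Closure}

\begin{lemma}\label{group}
Let $(x,P)\in\Gamma_l^{f,g}(r)$, $y=P(x)$ and $(y,Q)\in\Gamma_l^{g,h}(r)$. Then $(x,J_x(Q\circ P))\in\Gamma_l^{f,h}(r)$ and $(y,J_yP^{-1})\in\Gamma_l^{g,f}(r)$.
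\end{lemma}

\begin{proof}
The case $l=0$ is clear. We use induction and \eqref{crit}. Given a source move of length $d$ from the composite, answer it in the first game by $(x',P')$. Then answer the source move $y'=P'(x')$ in the second game by $(y',Q')$. For a target move proceed in the opposite order. By \eqref{comp}, both terms on the right of
\[
Q'\circ P'-Q\circ P=(Q'-Q)\circ P'+(Q\circ P'-Q\circ P)
\]
are bounded in $|\cdot|_{x',d}$. Since $Q\circ P$ satisfies \eqref{whit}, the pair $(x',J_{x'}(Q'\circ P'))$ is an answer. For the inverse, exchange the two kinds of moves and use $(P'^{-1}-P^{-1})\circ P'=P^{-1}\circ P-P^{-1}\circ P'$.
\end{proof}

The next lemma makes up for the discontinuity of $f$ and $g$.

\begin{lemma}\label{closed}
The closure of $\Gamma_{l+n+1}^M(r)$ is contained in $\Gamma_l^{2M}(r)$.
\end{lemma}

\begin{proof}
Say that $X,Y\subset R^n$ are \emph{matched} on a set of pairs $(x,P)$ if $x\in X\Leftrightarrow P(x)\in Y$ for all these pairs. Suppose that $X,Y$ are matched on $\Gamma_j^M(r)$. We claim that $\overline X,\overline Y$ are matched on the closure of $\Gamma_{j+1}^M(r)$.

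Let $(x,P)$ lie in that closure, with $x\in\overline X$. From a pair in $\Gamma^M_{j+1}(r)$ close to $(x,P)$, make a source move to a point of $X$ close to $x$. The answer yields a point of $Y$ as close to $P(x)$ as we please. Target moves give the converse. This proves the claim.

Write $\operatorname{fr}X=\overline X\setminus X$. By the claim, $\operatorname{fr}X$ and $\operatorname{fr}Y$ are matched on $\Gamma_{j+1}^M(r)$. Now take $X=f^{-1}(v)$ and $Y=g^{-1}(v)$, which are matched on $\Gamma_0^M(r)$. It follows that the closures of $\operatorname{fr}^jX$ and $\operatorname{fr}^jY$ are matched on the closure of $\Gamma_{n+1}^M(r)$, for all $j\leq n$. The operation $\operatorname{fr}$ lowers dimension, so $\operatorname{fr}^{n+1}X=\emptyset$ and
\[
X=\overline X\setminus\big(\overline{\operatorname{fr}X}\setminus(\cdots\setminus\overline{\operatorname{fr}^nX})\big).
\]
The same holds for $Y$. So $X,Y$ are matched on the closure of $\Gamma_{n+1}^M(r)$, for every $v$. This proves the case $l=0$.

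Finally, consider a move of length less than $r/M$ from a pair in the closure of $\Gamma_{j+1}^M(r)$. The $M$-answers to the same move from nearby pairs of $\Gamma_{j+1}^M(r)$ form a bounded set. A limit of them along a semialgebraic curve is an $M$-answer in the closure of $\Gamma_j^M(r)$. The lemma follows by induction on $l$.
\end{proof}

\subsection{Free Directions}

For $0<t\leq r$ put
\[
D_l(y,t,r)=\big\{[Q-\id]_{y,t}:\ (y,Q)\in\Gamma_l^{g,g}(r),\ |Q-\id|_{y,t}\lesssim1\big\}.
\]
Let $H_l(y,t)$ be the real span of $D_l(y,t,t)$. Then $0\in D_l(y,t,r)\subset H_l(y,t)$, and these sets decrease with $l$.

\begin{lemma}\label{dir}
\begin{itemize}
\item[(a)] $D_l(y,t,r)+D_{l+1}(y,t,r)\subset D_l(y,t,r)$.
\item[(b)] If $(x,P_1),(x,P_2)\in\Gamma_l^{f,g}(r)$ and $|P_2-P_1|_{x,t}\lesssim1$, then $[P_2-P_1]_{x,t}\in D_l(P_1(x),t,r)$.
\item[(c)] If $(y,Q_1),(y,Q_2)\in\Gamma_{l+1}^{g,g}(r)$ and $|Q_2-Q_1|_{y,t}\lesssim1$, then $[Q_2-Q_1]_{y,t}\in D_l(y,t,r)$.
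\end{itemize}
\end{lemma}

\begin{proof}
In each case we exhibit the required jet. It lies in $\Gamma_l^{g,g}(r)$ by Lemma \ref{group}, and its residue is computed by \eqref{comp}. The moves used have length $O(\omega(t)t^m)\ll t$, so by \eqref{small} they do not affect residues.

For (a), let $Q_1,Q_2$ represent the two summands. Answer the source move $Q_1(y)$ from $(y,Q_2)$ by $Q_2'$, and take $J_y(Q_2'\circ Q_1)$. For (b), take the jet of $P_2\circ P_1^{-1}$ at $P_1(x)$. For (c), answer the target move $Q_2(y)$ from $(y,Q_1)$ by $(y',Q_1')$, and take $J_y(Q_1'^{-1}\circ Q_2)$.
\end{proof}

Let $k\in\{m-1,m\}$, and let $H$ be a subspace of the real polynomial maps of degree at most $k$. Let $H^{\leq j}$ be its image under truncation to degree $j$. With $\Lambda=(m+1)\dim\cP$, define
\[
\rk H=\sum_{j=0}^k\dim H^{\leq j}+\begin{cases}\Lambda&\text{if }k=m,\\0&\text{if }k=m-1.\end{cases}
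\]
Put $\lambda_l(y,t)=\rk H_l(y,t)$, computed with $k=k(t)$. Ranks lie in $[0,2\Lambda]$, and every rank with $k=m$ exceeds every rank with $k=m-1$.

A \emph{label} at scale $r$ is a set $\cA$ of monomials $z^\beta e_i$ of degree at most $k(r)$. We write $\rk\cA$ for the rank of its span $\R^\cA$. We write $\pi$ for the projection that keeps only the monomials in $\cA$, over $\R$ or over $R$. If $\pi H=\R^\cA$, then $\pi$ maps $H^{\leq j}$ onto $(\R^\cA)^{\leq j}$ for each $j$. Counting dimensions, we find:
\begin{equation}\label{linalg}
\parbox{0.85\textwidth}{If $\pi H=\R^\cA$, then $\rk H\geq\rk\cA$. In case of equality, $\pi$ is injective on $H$, and the element of $H$ that projects to $a\in\cA$ has no terms of degree less than $\deg a$.}
\end{equation}
Order the monomials by degree and then lexicographically. Let $\cA(H)$ be the set of lowest monomials of the nonzero elements of $H$. For this label, $\pi:H\to\R^{\cA(H)}$ is bijective and $\rk\cA(H)=\rk H$.

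\begin{lemma}\label{section}
Suppose $\pi H_{l+1}(y,r)=\R^\cA$. Then there are a ball $U\subset R^\cA$ of positive real radius and a map $\sigma:U\to\cP$ such that $(y,\sigma(u))\in\Gamma_l^{g,g}(r)$ and
\[
|\sigma(u)-\id|_{y,r}\lesssim1,\qquad\pi\sN_{y,r}(\sigma(u)-\id)=u,\qquad|\sigma(u)-\sigma(u')|_{y,r}\lesssim|u-u'|.
\]
\end{lemma}

\begin{proof}
Let $X_M$ be the set of all $\pi\sN_{y,r}(Q-\id)$ with $(y,Q)\in\Gamma_l^M(r)$, for the pair $g,g$, and $|Q-\id|_{y,r}\leq M$. Its complexity is bounded independently of $M$. The set $\pi D_{l+1}(y,r,r)$ contains a basis of $\R^\cA$. By Lemma \ref{dir}(a), the standard part of $X_M$ contains any prescribed grid $\{0,\dots,N\}^\cA$ in this basis, once the real number $M$ is large. By Lemma \ref{thin}, some $X_M$ contains a ball of real radius. Select $\sigma$ on it. By Theorem \ref{par} and Lemma \ref{thin}, the Lipschitz bound holds on a smaller ball of real radius.
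\end{proof}

Next we show that free directions survive at smaller scales for as long as the rank does not increase.

\begin{lemma}\label{descent}
Suppose $\pi H_{l+3}(y,r)=\R^\cA$. Let $0<\rho\leq r$, and suppose $\lambda_l(y,t)\leq\rk\cA$ for all $t\in[\rho,r]$. Then $k(\rho)=k(r)$, $\pi D_l(y,\rho,r)=\R^\cA$, and $\pi$ is injective on $H_l(y,\rho)$.
\end{lemma}

\begin{proof}
The bound on the rank gives $k(t)=k(r)$ on $[\rho,r]$. Take $\sigma$ from Lemma \ref{section}, with values in $\Gamma_{l+2}^{g,g}(r)$, and let $u_0$ be the center of $U$. Passing from $\sN_{y,r}$ to $\sN_{y,t}$ divides the coefficients of degree $j$ by
\[
\gamma_j(t)=\frac{\omega(t)t^{m-j}}{\omega(r)r^{m-j}}\leq1,
\]
and $\gamma_j(t)$ is nondecreasing in $j$. Fix a small real $c\neq0$. For $a\in\cA$ put
\[
S_a(t)=\sigma\big(u_0+c\gamma_{\deg a}(t)\,a\big)-\sigma(u_0).
\]
Then $\pi\sN_{y,t}S_a(t)=ca$. By the Lipschitz bound, the coefficients of $\sN_{y,t}S_a(t)$ of degree at least $\deg a$ are bounded. Let $\chi(t)$ be the largest absolute value of the remaining coefficients, over all $a$, or $0$ if there are none. The function $\chi$ is semialgebraic and continuous, and $\chi(r)\lesssim1$.

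Suppose $t\in[\rho,r]$ and $\chi(t)\lesssim1$. By Lemma \ref{dir}(c), $[S_a(t)]_{y,t}\in D_{l+1}(y,t,r)$ for all $a$. So $\pi H_l(y,t)=\R^\cA$, and we are in the case of equality in \eqref{linalg}. Hence $\pi$ is injective on $H_l(y,t)$, and $\chi(t)\ll1$.

Thus $\chi(r)<1$, and $\chi$ never takes the value $1$ on $[\rho,r]$. Therefore $\chi(\rho)<1$, and the preceding paragraph applies at $t=\rho$. It gives the injectivity, and shows that $ca\in\pi D_{l+1}(y,\rho,r)$ for all $a\in\cA$ and all small real $c$. Now apply Lemma \ref{dir}(a).
\end{proof}

\begin{lemma}\label{mono}
\begin{itemize}
\item[(a)] If $\pi H_{l+1}(y,r)=\R^\cA$, there is a real $c>0$ such that $\pi H_l(y',r)=\R^\cA$ for $|y'-y|\leq cr$.
\item[(b)] Let $\kappa=6\Lambda+4$. Given $l,y,r$, there is a real $c>0$ such that $\lambda_l(y',t)\geq\lambda_{l+\kappa}(y,r)$ for $|y'-y|\leq cr$ and $0<t\leq r$.
\end{itemize}
\end{lemma}

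\begin{proof}
(a) Choose finitely many $(y,Q)\in\Gamma_{l+1}^{g,g}(r)$ whose residues project to a basis. For small $c$, each has an answer $(y',Q')\in\Gamma_l^{g,g}(r)$ to the source move $y'$. The residues $[Q'-\id]_{y',r}$ and $[Q-\id]_{y,r}$ differ by at most $Cc^\alpha$, with $C$ real and independent of $c$.

(b) By (a) and \eqref{linalg}, $\lambda_{l+\kappa-1}(y',r)\geq\lambda_{l+\kappa}(y,r)$. For $r'\in[t,r]$, apply Lemma \ref{descent} to the label $\cA(H_{j+3}(y',r'))$. Either $\lambda_j(y',t)\geq\lambda_{j+3}(y',r')$, or $\lambda_j(y',r'')>\lambda_{j+3}(y',r')$ for some $r''\in[t,r']$. Start with $r'=r$ and $j+3=l+\kappa-1$, and in the second case repeat with $r''$ and $j-3$. The second case occurs at most $2\Lambda$ times.
\end{proof}

\subsection{The Free Directions Form a Module}

Here we use that \eqref{eq} constrains only the values of a map. In a one-parameter family of solutions, the parameter may therefore be replaced by a function of the point. The following lemma does the same for the game.

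\begin{lemma}\label{shear}
Fix $y,r$ and a coordinate $z_i$. Let $p(s)=(x(s),P^s)$ be a smooth semialgebraic path in $\Gamma_l^{g,g}(r)$, on an interval $I$ of length $\asymp r$, with $|x(s)-y|\lesssim r$ and $|P^s-\id|_{y,r}\lesssim1$. Put
\[
\Phi^s(z)=P^{\,s+z_i-x_i(s)}(z),\qquad\tilde P^s=J_{x(s)}\Phi^s,\qquad\tilde p(s)=(x(s),\tilde P^s).
\]
Then $\tilde p(s)\in\Gamma_l^{g,g}(r)$ for some $s\in I$.
\end{lemma}

\begin{proof}
To \emph{shrink} an interval will mean to pass to a subinterval of length $\asymp r$, at distance $\gtrsim r$ from the old endpoints and from a finite set preparing the functions at hand. After shrinking $I$, \eqref{prep} gives $|x'(s)|\lesssim1$ and
\begin{equation}\label{joint}
|\partial_{s,z}^\gamma(P^s(z)-z)|\lesssim\omega(r)r^{m-|\gamma|}\qquad(|z-y|\lesssim r,\ |\gamma|\leq m+2).
\end{equation}
Since $\tilde P^s(x(s))=P^s(x(s))$, it follows that $\tilde p(s)\in\Gamma_0^{g,g}(r)$ on $I$. This settles the case $l=0$.

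Let $l\geq1$, assume the lemma for $l-1$, and suppose that the conclusion fails. The set of $M$ for which $\tilde p$ meets $\Gamma_l^M(r)$ is semialgebraic and contains no bounded element. So it omits some $M_*\gg1$. Select for each $s$ a move $\zeta(s)$ from $\tilde p(s)$, of length $d=d(s)\leq r/M_*$, that has no $M_*$-answer in $\Gamma_{l-1}^{M_*}(r)$. After shrinking, these moves are all of the same kind.

Put $z^*=\zeta(s)$ for source moves, and $z^*=(\tilde P^s)^{-1}(\zeta(s))$ for target moves. Put
\[
t=t(s)=s+z_i^*-x_i(s).
\]
Then $|t-s|\lesssim d\ll r$. After shrinking, \eqref{prep} gives $t'(s)=1+o(1)$, so $t$ can be used as a parameter.

Now play $\zeta(s)$ as a move of the same kind from $p(t)$. Its length is $O(d)$. Select an answer $\bar p(t)=(\bar x(t),\bar P^t)\in\Gamma_{l-1}^{g,g}(r)$. Shrink the interval of $t$ so that $\bar p$ is smooth and \eqref{leib} applies to $S_t=\bar P^t-P^t$ at $\bar x(t)$. The path $\bar p$ satisfies the hypotheses for $l-1$. So there is a value $t=t(s)$, which we now fix, such that $(\bar x,J_{\bar x}\bar\Phi)\in\Gamma_{l-1}^{g,g}(r)$, where $\bar x=\bar x(t)$ and $\bar\Phi(z)=\bar P^{\,t+z_i-\bar x_i}(z)$. We reach a contradiction by showing that this pair answers the move $\zeta(s)$ from $\tilde p(s)$.

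It has the correct source or target point, and $|\bar x-x(s)|\lesssim d$. We claim that
\[
e:=z_i^*-\bar x_i=O(\omega(d)d^m).
\]
For a source move $e=0$. For a target move, $P^t(z^*)=\Phi^s(z^*)$ is within $O(\omega(d)d^m)$ of $\tilde P^s(z^*)=\zeta(s)$, by \eqref{joint}. Also $P^t(\bar x)$ is within $O(\omega(d)d^m)$ of $\bar P^t(\bar x)=\zeta(s)$. Since $P^t$ is bi-Lipschitz, the claim follows.

With $\tau(z)=s+z_i-x_i(s)$ we have $t+z_i-\bar x_i=\tau(z)+e$. Hence
\[
\bar\Phi(z)-\Phi^s(z)=S_{t+z_i-\bar x_i}(z)+\big(P^{\tau(z)+e}(z)-P^{\tau(z)}(z)\big).
\]
The first term is bounded in $|\cdot|_{\bar x,d}$ by \eqref{leib}, since $|S_t|_{\bar x,d}\lesssim1$. By \eqref{joint}, the derivatives of order $j\leq m$ of the second term are $O(|e|\,\omega(r)r^{m-j-1})=O(\omega(d)d^{m-j})$. Finally, $\Phi^s$ satisfies \eqref{whit} near $x(s)$, again by \eqref{joint}. So $|J_{\bar x}\bar\Phi-\tilde P^s|_{x(s),d}\lesssim1$, as required.
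\end{proof}

\begin{corollary}\label{module}
If $H_l(y,r)=H_{l+1}(y,r)=H$, then $H$ is closed under multiplication by each $z_i$, followed by truncation to degree $k(r)$. Hence $z_ia\in\cA(H)$ whenever $a\in\cA(H)$ and $\deg a<k(r)$.
\end{corollary}

\begin{proof}
Take $\cA=\cA(H)$, and $\sigma$ as in Lemma \ref{section}, with $U$ centered at $u_0$. Given $w\in H$, put $P^s=\sigma(u_0+(s/r)\pi w)$ and $x(s)=y$. Write $v=s/r$ and $w(v)=\sN_{y,r}(P^s-\id)$. Since $\pi$ is injective on $H$, we have $w(v)=w_0+vw+o(1)$ in degrees up to $k(r)$, for a fixed $w_0\in H$.

After shrinking the interval, the derivatives of $w(v)$ up to order $m+2$ are bounded. By Taylor's formula, the last relation may then be differentiated $m$ times. Now $\sN_{y,r}(\tilde P^s-\id)$ is the truncation of $\sum_jw^{(j)}(v)z_i^j/j!$. So the residue of $\tilde P^s-\id$ is the truncation of $w_0+v_0w+z_iw$, where $v_0$ is the standard part of $v$. By Lemma \ref{shear} it lies in $H$ for some $s$.
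\end{proof}

\section{Patching Without a Partition of Unity}\label{patching}

Let $W\subset R^n$ be bounded, and let $\Delta:W\to(0,1]$ and $x\mapsto P_x\in\cP$ be semialgebraic. Assume that for $x,x'\in W$,
\begin{equation}\label{slow}
|x-x'|\leq\Delta(x)\quad\Longrightarrow\quad\tfrac12\leq\frac{\Delta(x')}{\Delta(x)}\leq2\quad\text{and}\quad|P_x-P_{x'}|_{x,\Delta(x)}\lesssim1.
\end{equation}
We say that $K$ \emph{solves} $A\subset W$ if, for some real $c\in(0,1)$, $K$ is a solution on $\bigcup_{x\in A}B(x,c\Delta(x))$ and $K-P_x$ is controlled on $B(x,c\Delta(x))$ for each $x\in A$.

\begin{lemma}\label{patch}
Suppose that $(B(x,\Delta(x)),P_x)$ has the extension property for every $x\in W$. If $K$ solves $A\subset W$, then some $G$ solves $W$ and agrees with $K$ on $A$.
\end{lemma}

\begin{proof}
Say that $X\subset W$ \emph{can be added} if, whenever some $K$ solves some $A$, there is $G$ that solves $A\cup X$ and agrees with $K$ on $A$. This property passes to subsets and finite unions.

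Up to a set of smaller dimension, a semialgebraic set of dimension $d$ is a finite union of graphs
\[
b(u)=(u,\phi(u)),\qquad u\in U,\quad U\subset R^d\text{ open},
\]
after permuting coordinates, with $\|Db\|\leq C_n$ for a real constant $C_n\geq1$. (Split the smooth part according to the largest Pl\"ucker coordinate of the tangent space, and decompose into cells.)

Put $\eta_d=(100C_n)^{-d-1}$. We prove by induction on $d$ that
\[
W\cap\bigcup_{x\in X}B(x,\eta_d\Delta(x))\quad\text{can be added if }X\subset W\text{ and }\dim X\leq d.
\]
The case $d=n$, $X=W$ is the lemma. For $d=-1$ there is nothing to prove. In the inductive step we may assume that $X=b(U)$ is one graph. Write $\eta=\eta_d$ and $\Delta_u=\Delta(b(u))$.

Let $K$ solve $A$ with constant $c$. Put $A^+=\bigcup_{x\in A}B(x,c\Delta(x)/2)$ and $B_u=B(b(u),\Delta_u/2)$. If $B(x,c\Delta(x)/2)$ meets $B_u$, then \eqref{slow} applies to $x$ and $b(u)$, in one order or the other. So the extension property gives a solution $G_u$ on $B_u$, equal to $K$ on $A^+\cap B_u$, with $G_u-P_{b(u)}$ controlled. By (U), we may take $G_u$ in a semialgebraic family. On the tube $\{(u,w):u\in U,\ |w-\phi(u)|<\Delta_u/2\}$ define
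\[
G(u,w)=G_u(u,w).
\]
This map satisfies \eqref{eq} and agrees with $K$ on $A^+$, but so far it is regular only in $w$.

\begin{claim}\label{slices}
There is a closed, nowhere dense $Z\subset R^d$, containing $\partial U$, such that $G-P_{b(u_0)}$ is controlled on $B(b(u_0),2\eta\Delta_{u_0})$ whenever $u_0\in U$ and $\dist(u_0,Z)\geq20\eta\Delta_{u_0}$.
\end{claim}

Grant this for a moment. Use $G$ on the balls of the claim and $K$ on $A^+$. The resulting map solves the union of $A$ and the sets $W\cap B(b(u_0),\eta\Delta_{u_0})$, for $u_0$ as in the claim.

For any other $u_0\in U$, follow $b$ along a shortest segment from $u_0$ to $Z$. We find a point $b^*$ of $X^*=\overline{b(U\setminus Z)}\setminus b(U\setminus Z)$ with $|b^*-b(u_0)|\leq20C_n\eta\Delta_{u_0}$. Note that $\dim X^*<d$. For each $b^*\in X^*$ select, when there is one, a point $x\in W$ with $|b^*-x|\leq20C_n\eta\Delta(x)$. The selected points form a set of dimension less than $d$. By \eqref{slow}, the point $x$ selected for our $b^*$ has $\Delta_{u_0}\leq2\Delta(x)$, and so
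\[
B(b(u_0),\eta\Delta_{u_0})\subset B(x,\eta_{d-1}\Delta(x)).
\]
By induction, what remains can be added.

\medskip\noindent\emph{Proof of Claim \ref{slices}.}
The case $d=0$ is trivial. Put $h(u,w)=G(u,w)-P_{b(u)}(u,w)$. Let $\Omega$ be the set of interior points of the tube near which $h$ is $C^{m+1}$. We put into $Z$ a nowhere dense set outside which $\Omega$ is dense in each slice $u=\mathrm{const}$ of the tube. For $z,z'\in\Omega$ and $|\beta|\leq m$ put
\[
\cR_\beta(z,z')=\partial^\beta(h-J_zh)(z').
\]
For $z=(u,w)\in\Omega$ and $z'=(u',w')\in\Omega\setminus\{z\}$, with $t=|z-z'|$, consider the quantities
\[
\text{(i)}\ \ \frac{|\partial^\beta h(z)|}{\omega(\Delta_u)\Delta_u^{m-|\beta|}},\qquad
\text{(ii)}\ \ \frac{|\cR_\beta(z,z')|}{\omega(t)t^{m-|\beta|}},\qquad
\text{(iii)}\ \ |J_zh-J_{z'}h|_{z,t}.
\]
In (ii) we require $u'=u$, and in (iii) we require $|u'-u|\leq8\eta\Delta_u$.

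For each of these finitely many quantities select a \emph{worst case} $z(u)$, or $(z(u),z'(u))$. By this we mean that the value there is at least half the smaller of $1/\epsilon$ and the supremum for the given $u$. To bound a quantity for given $u$, it suffices to bound it in the worst case.

Enlarge $Z$ so that it prepares the following functions of $u$: the entries of $Db$; the Taylor coefficients of $\partial_{u_i}P_{b(u)}$ at $b(u)$; the functions $w(u)-\phi(u)$ and all $\partial^\gamma h(z(u))$, $|\gamma|\leq m$, for every worst case; and $w'(u)-\phi(u)$ and all $\cR_\gamma(z(u),z'(u))$ for the worst cases of (ii).

Fix $u_0$ as in the claim and write $\Delta=\Delta_{u_0}$. For $|u-u_0|\leq19\eta\Delta$ we have $\dist(u,Z)\gtrsim\Delta$ and $\Delta/2\leq\Delta_u\leq2\Delta$. We work with such $u$. The ball of the claim lies in the tube. By \eqref{prep}, all the maps $z(u)$, and the maps $z'(u)$ from (ii), have bounded first derivatives.

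\emph{The polynomial part.} Let $S_u=\partial_{u_i}P_{b(u)}$ and $\|\cdot\|=|\cdot|_{b(u_0),\Delta}$. By \eqref{leib}, $\|\partial_u^\gamma S_u\|\lesssim\Delta^{-|\gamma|}\|S_u\|$. So for a small real $c'>0$, $S$ varies by at most $\|S_u\|/2$ on the segment from $u$ to $u+c'\Delta e_i$. The mean value theorem and \eqref{slow} now give $\Delta\|S_u\|\lesssim1$. Hence the derivatives of order $j\leq m+1$ of $(u,w)\mapsto(P_{b(u)}-P_{b(u_0)})(u,w)$ are $O(\omega(\Delta)\Delta^{m-j})$ on the ball. This map is therefore controlled, and it remains to treat $h$.

\emph{Bound for} (i). We use induction on the number of $u$-derivatives in $\beta$. If there are none, the bound holds because $G_u-P_{b(u)}$ is controlled. Let $|\beta|<m$ and $i\leq d$, and take the worst case for $\beta+e_i$. Then
\[
\partial_{u_i}\big[\partial^\beta h(z(u))\big]=\partial^{\beta+e_i}h(z(u))+\sum_{j>d}\partial_{u_i}z_j(u)\,\partial^{\beta+e_j}h(z(u)).
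\]
By \eqref{prep} and the induction hypothesis, the left side and the sum are $O(\omega(\Delta)\Delta^{m-|\beta|-1})$. This bounds (i).

For every worst case $z(u)$ we have the identity
\begin{equation}\label{movejet}
\partial_{u_i}\big[J_{z(u)}h\big]=\sum_{|\gamma|=m}\partial_{u_i}\big[\partial^\gamma h(z(u))\big]\frac{(\,\cdot-z(u))^\gamma}{\gamma!}.
\end{equation}
By (i) and \eqref{prep}, the coefficients on the right are $O(\omega(\Delta)/\Delta)$.

\emph{Bound for} (ii). We use the same induction. Without $u$-derivatives, $\cR_\beta$ involves only the restriction of $h$ to a slice, and the bound is known. Along the worst case for $\beta+e_i$,
\[
\partial_{u_i}[\cR_\beta]=\cR_{\beta+e_i}+\sum_{j>d}\partial_{u_i}z_j'(u)\,\cR_{\beta+e_j}-\partial^\beta\big(\partial_{u_i}[J_{z(u)}h]\big)(z'(u)).
\]
Since $t\lesssim\Delta$, the left side and the sum are $O(\omega(t)t^{m-|\beta|-1})$. By \eqref{movejet} the last term is $O(t^{m-|\beta|}\omega(\Delta)/\Delta)$, which is no larger. This bounds (ii).

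\emph{Bound for} (iii). Let $|u-u_0|\leq2\eta\Delta$, and let $z(u)$ and $z'=(u',w')$ be the worst case. Then $|u'-u_0|\leq18\eta\Delta$. By \eqref{movejet} along the segment from $u$ to $u'$,
\[
|J_{z(u)}h-J_{z(u')}h|_{z(u),|u-u'|}\lesssim1.
\]
The points $z(u')$ and $z'$ lie in the same slice, at distance $O(t)$ from each other. So (ii) completes the bound.

Thus the jets of $h$ satisfy the estimates of a controlled map on the part of $\Omega$ in the ball, which is dense. They extend to the Taylor field of a controlled map on the ball. That map is $h$, because $h$ is continuous on each slice and $\Omega$ is dense in each slice. This proves the claim and the lemma.
\end{proof}

\begin{corollary}\label{compact}
Let $B$ have radius $r\leq1$. Suppose that for each $x\in\overline B$ there is a real $c>0$ such that $(B(x,cr),P_0)$ has the extension property. Then $(B,P_0)$ has the extension property.
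\end{corollary}

\begin{proof}
Let $x_0$ be the center of $B$. Use the hypothesis at the points $x_0+r\xi$, with $\xi$ in the real closed unit ball. By compactness of that ball, a single real $c$ works for all $x\in B$. Apply Lemma \ref{patch} with $W=B$, $\Delta=cr$ and $P_x=P_0$.
\end{proof}

\section{Proof of Lemma \ref{main} (Main Lemma)}

We prove the following statement by downward induction on the integer $\lambda$.
\begin{itemize}
\item[$(*_\lambda)$] There is $L=L(\lambda,m,n)$ such that, if $(x_0,P_0)\in\Gamma_L(r)$ and $\lambda_L(P_0(x_0),r)\geq\lambda$, then $(B(x_0,cr),P_0)$ has the extension property for some real $c>0$.
\end{itemize}
For $\lambda>2\Lambda$ it is vacuous. By Corollary \ref{compact}, $(*_0)$ implies the Main Lemma.

Assume $(*_{\lambda+1})$ with $L=l_0$, and put
\[
l_1=l_0+\kappa,\qquad l_2=l_1+n+2,\qquad L=l_2+4.
\]
Let $x_0,P_0,r$ be as in $(*_\lambda)$, and let $y_0=P_0(x_0)$. If $\lambda_{l_0}(y_0,r)>\lambda$, we are done. Otherwise the nested spaces $H_l(y_0,r)$, $l_0\leq l\leq L$, all have rank $\lambda$, so they coincide with one space $H$. Let $\cA=\cA(H)$. Corollary \ref{module} applies to it.

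By the definition of $\Gamma_L(r)$ and Lemma \ref{mono}(a), there is a real $c_1\in(0,\frac1{10}]$ with the following properties, where $B_j=B(x_0,jc_1r)$.
\begin{itemize}
\item For each $x\in B_2$ there is $(x,P)\in\Gamma_{L-1}(r)$ with $|P-P_0|_{x,r}\lesssim1$.
\item $\pi H_{l_2+3}(y,r)=\R^\cA$ for $|y-y_0|\leq3c_1r$.
\end{itemize}
The second property holds in particular at $y=P(x)$, for any $x\in B_2$ and any $P$ with $|P-P_0|_{x,r}\lesssim1$.

We show that $(B_1,P_0)$ has the extension property. Let $A\subset B_1$, $c$ and $K$ be given. Multiply $K-P_0$ by a cutoff function, obtained by rescaling a finite sum of members of a real semialgebraic $C^{m+1}$ partition of unity. After decreasing $c$, we may thus assume that $K-P_0$ is defined and controlled on all of $B(x_0,r)$, and that $K$ is still a solution on the $cr$-neighborhood of $A$.

We write $|S|^\cA_{x,t}$ for the largest absolute value of a coefficient of $\pi\sN_{x,t}S$, with the same convention as before at $t=0$.

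\medskip\noindent\textbf{Step 1: The stopping scale.}
Let $\cB$ be the set of $(y,t)\in B(y_0,2r)\times(0,r]$ with $\lambda_{l_0}(y,t)>\lambda$. It is the union of an increasing sequence of semialgebraic sets $\cB_M$. Indeed, lower bounds for the dimensions of the spaces $H_{l_0}(y,t)^{\leq j}$ are witnessed by finitely many jets in some $\Gamma_{l_0}^M(t)$, with $|Q-\id|_{y,t}\leq M$, such that certain minors of their normalized coefficients are at least $1/M$ in absolute value. If $k(r)=m-1$, we also include in $\cB_M$ all pairs with $t\leq M\rho_0$. Put
\[
\delta_M(y)=\min\Big\{r,\ \inf\big\{|y-y'|+t:(y',t)\in(B(y_0,2r)\times(0,r])\setminus\cB_M\big\}\Big\}.
\]
This function is $1$-Lipschitz and increases with $M$. It is at least $\rho_0$ if $k(r)=m-1$. For $|y-y_0|\leq3c_1r$,
\begin{equation}\label{below}
0<t<\delta_M(y)\quad\Longrightarrow\quad\lambda_{l_0}(y,t)>\lambda.
\end{equation}
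Call $\rho\in[0,r]$ \emph{small at $y$} if $\rho\lesssim\delta_M(y)$ for some $M\in\mathbb N$. If $\lambda_{l_1}(y,t)>\lambda$, then $t$ is small at $y$, by Lemma \ref{mono}(b) and (U). So Lemma \ref{descent}, at levels $l_1$ and $l_2$, gives:
\begin{equation}\label{above}
\parbox{0.85\textwidth}{If $|y-y_0|\leq3c_1r$ and $\rho$ is not small at $y$, then $k(\rho)=k(r)$, $\pi D_{l_2}(y,\rho,r)=\R^\cA$, and $\pi$ is injective on $H_{l_1}(y,\rho)$.}
\end{equation}

\medskip\noindent\textbf{Step 2: Normalized jets.}
We claim that for each $x\in B_2$ there are $P_x$ and $M\in\mathbb N$ with
\begin{equation}\label{norm}
(x,P_x)\in\Gamma_{l_1+1}^M(r),\qquad|P_x-P_0|_{x,r}\leq M,\qquad|P_x-J_xK|^\cA_{x,\delta_M(P_x(x))}\leq M.
\end{equation}
For $x\in A$ we take $P_x=J_xK$. Moves of length $\ll r$ are then answered by jets of $K$, using the inverse function theorem for target moves.

For other $x$, let $\rho(P)$ be the smaller of $r$ and $\inf\{t>0:|P-J_xK|^\cA_{x,t}\leq1\}$. If $|P-P_0|_{x,r}\lesssim1$, then $|P-J_xK|^\cA_{x,\rho(P)}\lesssim1$. For $M\in R$ exceeding a large real number, put
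\[
\vartheta(M)=\inf\big\{\rho(P):(x,P)\in\Gamma_{l_2}^M(r),\ |P-P_0|_{x,r}\leq M\big\}.
\]
This is a nonincreasing semialgebraic function. If $\vartheta(M)=0$ for a real $M$, then $\rho(P)=0$ at some point of the closure of the set of competitors. Lemma \ref{closed} then gives \eqref{norm}.

Otherwise, let $Z$ be a finite set preparing $\vartheta$, and take a large real $M$ that exceeds every bounded element of $Z$ by at least $1$. By \eqref{prep},
\begin{equation}\label{nodrop}
\vartheta(M')\asymp\vartheta(M)>0\qquad\text{for every real }M'\geq M.
\end{equation}
Choose a competitor $P$ with $\rho=\rho(P)\leq2\vartheta(M)$. If $\rho$ is small at $y=P(x)$, we have \eqref{norm}.

Suppose it is not. By \eqref{above} there is $(y,Q)\in\Gamma_{l_2}^{g,g}(r)$, with $|Q-\id|_{y,\rho}\lesssim1$, such that $\pi[Q-\id]_{y,\rho}$ is the standard part of $-\pi\sN_{x,\rho}(P-J_xK)$. Put $P'=J_x(Q\circ P)$. By Lemma \ref{group}, $(x,P')\in\Gamma_{l_2}(r)$. By \eqref{comp},
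\[
|P'-P|_{x,\rho}\lesssim1,\qquad|P'-J_xK|^\cA_{x,\rho}\ll1.
\]
So $P'$ is a competitor for some real $M'$, and $\rho(P')\ll\rho$. This contradicts \eqref{nodrop}, and proves the claim.

By (U), one $M$ works in \eqref{norm} for all $x\in B_2$. We select $P_x$ semialgebraically, keeping $P_x=J_xK$ on $A$. Write $y_x=P_x(x)$.

\medskip\noindent\textbf{Step 3: Rigidity.}
Let $x\in B_2$, $(x,P)\in\Gamma_{l_1}(r)$, $S=P-P_x$ and $0\leq\rho\leq r$. We claim that
\begin{equation}\label{rigid}
|S|_{x,r}\lesssim1,\quad|S|^\cA_{x,\rho}\lesssim1\quad\Longrightarrow\quad|S|_{x,\max\{\rho,\delta_{M'}(y_x)\}}\lesssim1\ \text{ for some }M'\in\mathbb N.
\end{equation}
We may assume $S\neq0$. Choose a real $C>|S|_{x,r}$, and $t\in(0,r)$ with $|S|_{x,t}=C$. If $t\lesssim\rho$, or if $t$ is small at $y_x$, we are done.

Otherwise \eqref{above} applies at scale $t$. The residue $[S]_{x,t}$ lies in $H_{l_1}(y_x,t)$ by Lemma \ref{dir}(b). Since $\rho\ll t$, \eqref{small} gives $\pi[S]_{x,t}=0$. Hence $[S]_{x,t}=0$. But some coefficient of $\sN_{x,t}S$ has absolute value $C$, and it has degree at most $k(t)$. Indeed, if $k(t)=m-1$, then $\omega(t)=\omega(r)$, so the coefficients of degree $m$ are at most $|S|_{x,r}<C$. This contradiction proves \eqref{rigid}.

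\medskip\noindent\textbf{Step 4: Compatibility.}
We claim that, after increasing $M$, all $x,x'\in B_2$ satisfy
\begin{equation}\label{compat}
|P_x-P_{x'}|_{x,t}\lesssim1,\qquad\text{where }t=\max\{|x-x'|,\ \delta_M(y_x),\ \delta_M(y_{x'})\}.
\end{equation}
By (U) it suffices to find such an $M$ for each pair separately. If $|x-x'|\asymp r$, \eqref{norm} suffices. Otherwise answer the source move $x'$ from $(x,P_x)$ by $(x',P)\in\Gamma_{l_1}(r)$. Let $t$ be defined with the constant $M$ of \eqref{norm}, and write
\[
P-P_{x'}=(P-P_x)+(P_x-J_xK)+(J_xK-J_{x'}K)+(J_{x'}K-P_{x'}).
\]
The first, third and fourth terms are bounded in $|\cdot|^\cA_{x',t}$. The second is bounded in $|\cdot|^\cA_{x,t}$.

When we re-expand the second term at $x'$, the coefficient of $a\in\cA$ receives contributions only from multiples of $a$. By Corollary \ref{module}, these lie in $\cA$, unless they have degree $m$ and $k(r)=m-1$. In that case $t\geq\rho_0$, so the normalized coefficients of degree $m$ are at most $|P_x-J_xK|_{x,r}\lesssim1$. Thus $|P-P_{x'}|^\cA_{x',t}\lesssim1$, and \eqref{rigid} at $x'$ gives \eqref{compat}.

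Fix this $M$ and put $\delta(x)=\delta_M(y_x)$. By \eqref{compat},
\[
|\delta(x)-\delta(x')|\leq|y_x-y_{x'}|\leq2|x-x'|+o(t).
\]
Consequently
\begin{equation}\label{slow2}
\tfrac12\delta(x)\leq\delta(x')\leq2\delta(x)\qquad\text{if }|x-x'|\leq\delta(x)/10.
\end{equation}

\medskip\noindent\textbf{Step 5: Construction of the solution.}
Put $W=\{x\in B_1:\delta(x)>0\}$ and $\Delta=c_1\delta$. By \eqref{compat} and \eqref{slow2}, condition \eqref{slow} holds.

Let $x\in W$ and $x'\in\overline B(x,\Delta(x))\subset B_2$. Then $\Delta(x)<\delta(x')$, so $\lambda_{l_0}(y_{x'},\Delta(x))>\lambda$ by \eqref{below}. Also $(x',P_{x'})\in\Gamma_{l_0}(\Delta(x))$ and $|P_{x'}-P_x|_{x,\Delta(x)}\lesssim1$. By $(*_{\lambda+1})$ and Corollary \ref{compact}, $(B(x,\Delta(x)),P_x)$ has the extension property.

Since $P_x=J_xK$ on $A$, the map $K$ solves $A\cap W$. Lemma \ref{patch} gives a map $G$ that solves $W$, with some constant $c'$, and agrees with $K$ on $A\cap W$. On $B_1\setminus W$ put $G(x)=P_x(x)$. Then $G$ is semialgebraic, satisfies \eqref{eq} on $B_1$, and agrees with $K$ on $A$.

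It remains to check its regularity. Let $\hat P_x=J_xG$ on $W$ and $\hat P_x=P_x$ on $B_1\setminus W$. In both cases $|\hat P_x-P_x|_{x,\delta(x)}\lesssim1$, and so $|\hat P_x-P_0|_{x,r}\lesssim1$. We claim that
\[
|\hat P_x-\hat P_{x'}|_{x,|x-x'|}\lesssim1\qquad\text{for all }x,x'\in B_1.
\]
If $|x-x'|<c'\max\{\Delta(x),\Delta(x')\}$, this holds because $G$ solves $W$. Otherwise $\delta(x),\delta(x')\lesssim|x-x'|$, and it follows from \eqref{compat}. Hence $G$ is $C^m$ on $B_1$ with Taylor field $\hat P_x$, and $G-P_0$ is controlled.

This proves $(*_\lambda)$. Lemma \ref{main} follows, and with it Theorems \ref{t1}, \ref{t2} and \ref{t3}. \qed

\begin{thebibliography}{99}
\small
\bibitem{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969), 23--58.
\bibitem{AT} M. Aschenbrenner and A. Thamrongthanyalak, \emph{Whitney's extension problem in o-minimal structures}, Rev. Mat. Iberoam. 35 (2019).
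\bibitem{BC} E. Bierstone and J.-B. Campesato, \emph{$C^m$ solutions of semialgebraic equations on curves}, arXiv:2610.07210.
\bibitem{BCM} E. Bierstone, J.-B. Campesato and P. D. Milman, \emph{$C^m$ solutions of semialgebraic or definable equations}, Adv. Math. 385 (2021), 107777.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{CFIK} J. Carruth, A. Frei-Pearson, A. Israel and B. Klartag, \emph{A coordinate-free proof of the finiteness principle for Whitney's extension problem}, Rev. Mat. Iberoam. 36 (2020).
\bibitem{CRS} M. Coste, J. M. Ruiz and M. Shiota, \emph{Approximation in compact Nash manifolds}, Amer. J. Math. 117 (1995), 905--927.
\bibitem{vdD1} L. van den Dries, \emph{The field of reals with a predicate for the powers of two}, Manuscripta Math. 54 (1985), 187--195.
\bibitem{vdD2} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge Univ. Press, 1998.
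\bibitem{F} C. Fefferman, \emph{A sharp form of Whitney's extension theorem}, Ann. of Math. 161 (2005), 509--577.
\bibitem{FK} C. Fefferman and B. Klartag, \emph{Fitting a $C^m$-smooth function to data I}, Ann. of Math. 169 (2009), 315--346.
\bibitem{FL} C. Fefferman and G. K. Luli, \emph{$C^m$ semialgebraic sections over the plane}, J. Math. Soc. Japan 74 (2022); arXiv:2101.06334.
\bibitem{FS} G. Fichou and M. Shiota, \emph{Analytic equivalence of normal crossing functions on a real analytic manifold}, arXiv:0811.4569.
\bibitem{FM} H. Friedman and C. Miller, \emph{Expansions of o-minimal structures by fast sequences}, J. Symbolic Logic 70 (2005), 410--418.
\bibitem{H} I. Halupczok, \emph{Non-Archimedean Whitney stratifications}, Proc. London Math. Soc. 109 (2014).
\bibitem{JL} F. Jiang and G. K. Luli, \emph{Semialgebraic $C^m$ solutions to a univariate system of linear inequalities with Nash forcing}, arXiv:2610.22772.
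\bibitem{Mi} J. Milnor, \emph{Two complexes which are homeomorphic but combinatorially distinct}, Ann. of Math. 74 (1961), 575--590.
\bibitem{P1} A. Parusi\'nski, \emph{Lipschitz stratification of subanalytic sets}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994), 661--696.
\bibitem{P2} A. Parusi\'nski, \emph{On the preparation theorem for subanalytic functions}, in New Developments in Singularity Theory, Kluwer, 2001.
\bibitem{PR} A. Parusi\'nski and A. Rainer, \emph{Definable Lipschitz selections for affine-set valued maps}, arXiv:2306.09155.
\bibitem{S1} M. Shiota, \emph{Nash Manifolds}, Lecture Notes in Math. 1269, Springer, 1987.
\bibitem{S2} M. Shiota, \emph{Analytic and Nash equivalence relations of Nash maps}, arXiv:1004.4093.
\bibitem{SY} M. Shiota and M. Yokoi, \emph{Triangulations of subanalytic sets and locally subanalytic manifolds}, Trans. Amer. Math. Soc. 286 (1984), 727--750.
\end{thebibliography}
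\end{document}
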